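\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\bs}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}

\title{Homeomorphisms of function spaces preserve dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Tychonoff space $X$, let $C_p(X)$ be the space of continuous real-valued functions on $X$ with the topology of pointwise convergence. We show that if $C_p(X)$ and $C_p(Y)$ are homeomorphic, then $X$ and $Y$ have the same covering dimension. This solves a problem of Arhangel'skii. The proof compares, by gluing, the finite sets that govern a nonlinear map near two different functions. The same comparison shows that homeomorphisms of function spaces preserve the Lindel\"of number and the Menger property, that there is an infinite compact metrizable space $M$ with $C_p(M)$ not homeomorphic to its square, and that $C_p(X)$ is never homeomorphic to an infinite dimensional Banach space in its weak topology.
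\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s1}

How much of a topological space $X$ can be recovered from the set $C(X)$ of its continuous real-valued functions depends on the structure that one retains. A compact Hausdorff space is determined by the ring $C(X)$ (Gelfand and Kolmogorov \cite{GK}) and by the lattice $C(X)$ (Kaplansky \cite{K}). Feng and Leung \cite{FL} showed that it is enough to know for which triples $f,g,h$ the functions $f-h$ and $g-h$ are disjoint.

Here we retain only the topology of pointwise convergence, and write $C_p(X)$ for the resulting space. Tychonoff spaces $X$ and $Y$ are {\em $t$-equivalent} if $C_p(X)$ and $C_p(Y)$ are homeomorphic. This relation is rather coarse. It identifies $[0,1]$ with $\R$ \cite{GuK}, and $\Q$ with a convergent sequence \cite{DMM}. A long-standing problem of Arhangel'skii asks whether $t$-equivalent spaces must have the same dimension; see \cite{Ar1} and the survey \cite{M3}.

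Pestov \cite{Pe} proved that linear homeomorphisms preserve dimension, and Gul'ko \cite{Gu} extended this to uniform homeomorphisms. For arbitrary homeomorphisms, Okunev \cite{O1,O2} introduced finite approximate supports, which give rise to upper semicontinuous set-valued maps between parts of $X$ and $Y$. Cauty \cite{Ca} showed that the Hilbert cube is not $t$-equivalent to a finite dimensional compactum. Marciszewski \cite{M2} proved that each of two $t$-equivalent separable metrizable spaces is a countable union of $G_\delta$ sets that embed in the other; see also \cite{Kr1}. As far as we know, it has remained undecided whether $[0,1]$ is $t$-equivalent to the square, or to the Cantor set. A simple example shows why conclusions of these types cannot decide the matter.

\bigskip

\noindent{\bf Example}. Binary expansion maps the Cantor set onto $[0,1]$, and its inverse is an upper semicontinuous map whose values have at most two points. Moreover, $[0,1]$ is the union of its irrational points and countably many singletons. All of these are $G_\delta$ sets that embed in the Cantor set.

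\bigskip

We solve Arhangel'skii's problem affirmatively for all Tychonoff spaces. The guiding idea comes from \cite{FL}. There, a nonlinear map has a separate support structure at each base function, and two such structures are forced to agree by testing the map on a function glued from the two base functions \cite[Proposition 2.5]{FL}. Our maps do not preserve disjointness, so the theorems of \cite{FL} do not apply, but the same test is available. Let $T$ be continuous, with $T0=0$. Continuity at $0$ gives a finite set on which $f$ need only be small for $Tf(y)$ to be small. Continuity at a second function $h$ gives a finite set on which $f$ need only agree with $h$ for $Tf(y)$ to be large. Gluing $0$ to $h$ ties the two sets together, and this rules out the jumps seen in the example. Gul'ko \cite{Gu} also intersects supports by gluing, but his argument rests on uniform continuity.

The paper is arranged as follows. In \S\ref{s2} we carry out the comparison and prove the basic result, Theorem \ref{t-sel}: on a separable function space, approximate supports can be selected continuously on each member of a countable {\em closed} cover.

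\S\ref{s3} deals with dimension. Theorem \ref{t-dec} replaces the $G_\delta$ sets in Marciszewski's theorem by closed sets. A reduction to countable rings of functions, in the manner of \cite{Gu}, then gives the main result, Theorem \ref{t-dim}.

\S\ref{s4} concerns Arhangel'skii's questions whether $t$-equivalence preserves the Lindel\"of and Menger properties \cite{Ar1,Ar2}. For linear homeomorphisms, the Lindel\"of property was treated by Velichko \cite{V}, the Lindel\"of number by Bouziad \cite{Bo}, and the Menger property by Krupski \cite{Kr3}. Arbit \cite{Arb} treated uniform homeomorphisms and large Lindel\"of numbers. Theorems \ref{t-lin} and \ref{t-men} answer both questions, and need only a topological embedding of one function space in the other.

Arhangel'skii also asked whether $C_p(X)$ is homeomorphic to its square for infinite $X$. Counterexamples are known among nonmetrizable compact spaces \cite{M1} and among noncompact metrizable spaces \cite{KM1}. For the Cook continuum, which is compact and metrizable, linear and uniform homeomorphisms were excluded in \cite{Po} and \cite{vMPP}. In \S\ref{s5} we exclude all homeomorphisms (Theorem \ref{t-cook}).

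Finally, \S\ref{s6} compares pointwise and weak topologies. Krupski and Marciszewski \cite{Kr2,KM2} asked whether $C_p(K)$ can be homeomorphic to $C(L)$ with the weak topology for infinite compact spaces $K,L$, and ruled this out for several classes of compacta. The question was extended to general Banach spaces in \cite{KLM}. The negative answer follows from an automatic boundedness result, Theorem \ref{t-bdd}.

\section{Generalities}\label{s2}

Throughout the paper, $X$ and $Y$ are nonempty Tychonoff spaces, and every set of real-valued functions carries the topology of pointwise convergence. We write $C_*(X)$ for the bounded functions in $C(X)$. The symbol $A(X)$ stands for either $C(X)$ or $C_*(X)$, and likewise $A(Y)$; the two choices are independent. For a finite set $F$, put $\|f\|_F=\max_{x\in F}|f(x)|$, with $\|f\|_\emptyset=0$.

The following is a variant of the compatibility condition of \cite{FL}. An additive subgroup $A$ of $C(X)$ containing the constant $1$ is {\em compatible} if, for any $h\in A$, $x\in X$ and open neighborhood $O$ of $x$, there is a function $\chi:X\to[0,1]$ so that $\chi=1$ near $x$, $\chi=0$ outside $O$ and $\chi h\in A$. Both $C(X)$ and $C_*(X)$ are compatible. A compatible group has the following properties.
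\begin{enumerate}
\item[(C1)] If $h\in A$ and $O$ is an open set containing a finite set $G$, there exists $u\in A$ so that $|u|\leq|h|$, $u=h$ on $G$ and $u=0$ outside $O$.
\item[(C2)] If $h\in A$ and $O$ is an open neighborhood of $x$, there exists $u\in A$ so that $|u|\leq |h|$, $u=0$ near $x$ and $u=h$ outside $O$.
\item[(C3)] If $G$ is finite, $x\notin G$ and $N\in\N$, there exists $u\in A$ so that $u(x)=N$ and $u=0$ on $G$.
\end{enumerate}
For (C1), add up functions $\chi h$ associated with disjoint neighborhoods of the points of $G$. For (C2), take $h-\chi h$. Property (C3) is (C1) for a constant function.

A {\em function ring} on $X$ is a subset $A$ of $C(X)$ that contains the rational constants and is closed under sums, products and absolute values. It is then closed under finite maxima and minima. Any set $D\subseteq A(X)$ generates a function ring contained in $A(X)$, of cardinality at most $|D|+\aleph_0$. Given a function ring $A$, define
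\[ e_A:X\to\R^A,\quad e_A(x)=(f(x))_{f\in A},\qquad\text{and}\qquad X_A=e_A(X).\]
If $A$ is countable, then $X_A$ is separable and metrizable. Every $f\in A$ is the composition of $e_A$ with a coordinate function, so we may regard $A$ as a subset of $C(X_A)$. Since $e_A$ maps onto $X_A$, this does not change the topology of $A$.

\begin{lem}\label{l-ring}
A function ring $A$ is a compatible subgroup of $C(X_A)$.
\end{lem}

\begin{proof}
Let $O$ be a neighborhood of $z$ in $X_A$. There are $f_1,\dots,f_k\in A$ and rational numbers $q_1,\dots,q_k,r$ so that the function $\rho=\max_j|f_j-q_j|$ satisfies $z\in\{\rho<r\}\subseteq O$. Choose a rational $s$ with $\rho(z)<s<r$. The function $\chi=\min\{1,(r-\rho)^+/(r-s)\}$ belongs to $A$, equals $1$ near $z$ and vanishes outside $O$. Also, $\chi h\in A$ for all $h\in A$.
\end{proof}

For the rest of this section, $A$ is a compatible subgroup of $C(X)$ and $T:A\to C(Y)$ is a continuous map with $T0=0$.

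\begin{Def}
Let $y\in Y$, $h\in A$ and $\delta,\ep,\lambda>0$. A finite set $F\subseteq X$ is a {\em $(\delta,\ep)$-control set} for $y$ if
\[ f\in A,\ \|f\|_F<\delta\implies |Tf(y)|\leq\ep.\]
A finite set $G\subseteq X$ is an {\em $(h,\lambda)$-witness set} for $y$ if
\[ f\in A,\ f=h\text{ on }G\implies |Tf(y)|>\lambda.\]
\end{Def}

Control sets are essentially Okunev's approximate supports \cite{O1}. By continuity of $T$ at $0$, for any $y$ and $\ep$ there is a $(\delta,\ep)$-control set with $\delta$ rational. By continuity of $T$ at $h$, there is an $(h,\lambda)$-witness set for $y$ whenever $|Th(y)|>\lambda$. The next proposition plays the two kinds of sets against each other.

\begin{prop}\label{p-key}
Let $h\in A$, $\delta>0$ and $0<\ep<\lambda$. Let $K\subseteq U\subseteq X$, with $K$ closed and $U$ open. Suppose that $S\subseteq Y$ and that $\xi:S\to K$ is any map such that each $y\in S$ has a $(\delta,\ep)$-control set $F$ and an $(h,\lambda)$-witness set $G$ with
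\[ \|h\|_{F\bs\{\xi(y)\}}<\delta\quad\text{and}\quad G\cap U\subseteq\{\xi(y)\}.\]
Then $\xi$ extends to a continuous map $\xi:\ol{S}\to X$. Furthermore, if $y\in\ol S$, then $|Th(y)|>\ep$ and $\xi(y)$ lies in every $(h,\ep)$-witness set for $y$.
\end{prop}

\begin{proof}
The hypotheses give the following for all $u\in A$ and $y\in S$.
\begin{enumerate}
\item[(a)] If $|u|\leq|h|$ and $u(\xi(y))=0$, then $|Tu(y)|\leq\ep$.
\item[(b)] If $u=h$ outside $U$ and at $\xi(y)$, then $|Tu(y)|>\lambda$.
\end{enumerate}
Fix $y_0\in\ol S$. By (b) and the continuity of the function $Th$, we have $|Th(y_0)|\geq\lambda>\ep$. Let $G_0$ be any $(h,\ep)$-witness set for $y_0$.

\medskip
\noindent\underline{Claim}. There exists $z\in G_0$ so that $y_0\in\ol{\xi^{-1}(O)}$ for every neighborhood $O$ of $z$.
\medskip

Suppose not. As $G_0$ is finite, it is contained in an open set $O$ with $y_0\notin\ol{\xi^{-1}(O)}$. Hence $y_0$ is in the closure of $S\bs\xi^{-1}(O)$. By (C1), choose $u\in A$ with $|u|\leq|h|$, $u=h$ on $G_0$ and $u=0$ outside $O$. By (a), $|Tu|\leq\ep$ on $S\bs\xi^{-1}(O)$, and so $|Tu(y_0)|\leq\ep$. This is impossible, since $u=h$ on the witness set $G_0$. The claim follows.

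Since $\xi(S)\subseteq K$ and $K$ is closed, $z\in K\subseteq U$. Let $O\subseteq U$ be an open neighborhood of $z$. By (C2), choose $u\in A$ so that $|u|\leq|h|$, $u=h$ outside $O$, and $u=0$ on a neighborhood $O'$ of $z$. By (a), $|Tu|\leq\ep$ on $\xi^{-1}(O')$, so the claim gives $|Tu(y_0)|\leq\ep$. Thus
\[ W=\{y\in Y:|Tu(y)|<\lambda\}\]
is an open neighborhood of $y_0$. If $y\in S$ and $\xi(y)\notin O$, then (b) shows that $y\notin W$. Therefore
\begin{equation}\label{e-lim} \xi(W\cap S)\subseteq O.\end{equation}

We have shown that $\xi(y)\to z$ as $y\to y_0$ in $S$. In particular, $z$ does not depend on the choice of $G_0$, so it lies in every $(h,\ep)$-witness set for $y_0$. If $y_0\in S$, then (\ref{e-lim}) also gives $z=\xi(y_0)$. Hence setting $\xi(y_0)=z$ extends $\xi$ to $\ol S$. Since $W$ is open, (\ref{e-lim}) implies that $\xi(W\cap\ol S)\subseteq\ol O$. As $X$ is regular, the extension is continuous at $y_0$.
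\end{proof}

\begin{thm}\label{t-sel}
Assume that $A$ is separable and let $\ep>0$. There is a countable cover $(P_k)$ of $Y$ by closed sets and, for each $k$, there are a number $\delta_k>0$, an integer $n_k\geq0$, continuous maps $\xi_{k,i}:P_k\to X$ and functions $h_{k,i}\in A$, $1\leq i\leq n_k$, so that the following hold for all $y\in P_k$.
\begin{enumerate}
\item $\{\xi_{k,i}(y):1\leq i\leq n_k\}$ is a $(\delta_k,\ep)$-control set for $y$.
\item For each $i$, $|Th_{k,i}(y)|>\ep$, and $\xi_{k,i}(y)$ lies in every $(h_{k,i},\ep)$-witness set for $y$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a countable dense subset $A_0$ of $A$. Given $y\in Y$, choose a rational $\delta>0$ and a $(\delta,\ep)$-control set $F=\{x_1(y),\dots,x_n(y)\}$ for $y$, with $n$ as small as possible for this $\delta$. Let $1\leq i\leq n$. By minimality, the open set
\[ \{h\in A:\|h\|_{F\bs\{x_i(y)\}}<\delta,\ |Th(y)|>\ep\}\]
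is nonempty, so it contains some $h_i\in A_0$. Choose a rational $\lambda_i$ with $\ep<\lambda_i<|Th_i(y)|$, and an $(h_i,\lambda_i)$-witness set $G_i$ for $y$. By (C3) and density, there exists $a_i\in A_0$ so that
\[ a_i(x_i(y))>2\quad\text{and}\quad a_i<1\text{ on }G_i\bs\{x_i(y)\}.\]
Call $(\delta,n,(h_i,\lambda_i,a_i)_{i=1}^n)$ the type of $y$. Only countably many types occur.

Let $S$ be the set of all points of one type, and let $P=\ol S$. For each $i$, Proposition \ref{p-key} applies to the map $y\mapsto x_i(y)$ on $S$, with
\[ h=h_i,\quad\lambda=\lambda_i,\quad K=\{a_i\geq2\},\quad U=\{a_i>1\}.\]
It yields a continuous extension $\xi_i:P\to X$ satisfying (2).

To verify (1), let $y_0\in P$, and let $f\in A$ satisfy $|f(\xi_i(y_0))|<\delta$ for all $i$. By continuity, $|f(x_i(y))|<\delta$ for all $i$ and all $y\in S$ sufficiently near $y_0$. For these $y$ we have $|Tf(y)|\leq\ep$. Hence $|Tf(y_0)|\leq\ep$.
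\end{proof}

\noindent{\bf Remark}. Suppose that $X$ admits a continuous injection into a separable metrizable space. Then some countable function ring in $C_*(X)$ separates the points of $X$. By Lemma \ref{l-ring} and (C1), it interpolates arbitrary rational values on finite sets. Hence $A(X)$ is separable.

\section{Dimension}\label{s3}

We write $\dim X\leq n$ if every finite cover of $X$ by cozero sets is refined by a finite cover by cozero sets in which each point lies in at most $n+1$ members. For normal spaces this is the usual covering dimension. The following standard facts will be used; see \cite{E1,E2}.
\begin{enumerate}
\item[(D1)] $\dim\beta X=\dim X$.
\item[(D2)] Among separable metrizable spaces, the condition $\dim\leq n$ passes to subspaces and to countable unions of closed subspaces.
\item[(D3)] (Marde\v{s}i\'c \cite{Mar}) If $L$ is compact Hausdorff and $\dim L\leq n$, then every continuous map from $L$ to a compact metrizable space factors through a continuous map of $L$ onto a compact metrizable space of dimension at most $n$.
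\item[(D4)] The limit of an inverse sequence of compact metrizable spaces of dimension at most $n$ has dimension at most $n$.
\end{enumerate}

\subsection{Separable function spaces}

\begin{thm}\label{t-dec}
Let $A$ and $B$ be separable compatible subgroups of $C(X)$ and $C(Y)$ respectively. If $A$ and $B$ are homeomorphic, then $Y$ is a countable union of closed sets, each of which is homeomorphic to a closed subset of $X$.
\end{thm}

\begin{proof}
Let $T:A\to B$ be a homeomorphism. Replacing $T$ by $T-T0$, we may assume that $T0=0$. Apply Theorem \ref{t-sel} to $T$ with $\ep=1$ to obtain $P_k$, $\delta_k$ and $\xi_{k,i}$. For each $k$, apply it again to $T^{-1}$ with $\ep=\delta_k/2$. This gives a countable closed cover $(Q_{k,l})_l$ of $X$ and, for each $l$, finitely many continuous maps $\eta_{k,l,j}:Q_{k,l}\to Y$.

For a quadruple $s=(k,i,l,j)$, write $P=P_k$, $\xi=\xi_{k,i}$, $Q=Q_{k,l}$ and $\eta=\eta_{k,l,j}$, and put
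\begin{align*}
Y_s&=\{y\in P:\xi(y)\in Q,\ \eta(\xi(y))=y\},\\
X_s&=\{x\in Q:\eta(x)\in P,\ \xi(\eta(x))=x\}.
\end{align*}
These sets are closed, and $\xi$ and $\eta$ restrict to mutually inverse homeomorphisms between them. It remains to show that the sets $Y_s$ cover $Y$.

Let $y\in P_k$. For each $i$, set $x_i=\xi_{k,i}(y)$ and choose $l_i$ with $x_i\in Q_{k,l_i}$. Let $G$ be the finite set of all points $\eta_{k,l_i,j}(x_i)$. If $y\notin G$, then (C3) gives $g\in B$ with $g(y)=2$ and $g=0$ on $G$. By Theorem \ref{t-sel}(1) for $T^{-1}$, we have $|T^{-1}g(x_i)|\leq\delta_k/2$ for all $i$. The same property for $T$ then gives $|g(y)|\leq1$, a contradiction. So $y\in G$, which means that $y\in Y_s$ for some $s$.
\end{proof}

\begin{cor}\label{c-dec}
Under the assumptions of Theorem \ref{t-dec}, if $X$ and $Y$ are separable metrizable spaces, then $\dim X=\dim Y$.
\end{cor}

\begin{proof}
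Use Theorem \ref{t-dec}, (D2) and symmetry.
\end{proof}

\noindent{\bf Remark}. For separable metrizable spaces, Theorem \ref{t-dec} shows that $t$-equivalence preserves every topological property that passes to closed subspaces and to countable closed unions. The word ``countable'' cannot be replaced by ``finite'', since $[0,1]$ and $\R$ are $t$-equivalent \cite{GuK}.

\subsection{The general case}

\begin{lem}\label{l-red}
Let $T:A(X)\to A(Y)$ be a bijection and let $D\subseteq A(Y)$ be countable. If $\dim X\leq n$, then there is a countable function ring $A\subseteq A(X)$ so that $T(A)$ is a function ring containing $D$ and $\dim X_A\leq n$.
\end{lem}

\begin{proof}
For a countable set $H\subseteq A(X)$, let $\pi_H$ be the continuous extension to $\beta X$ of the map $x\mapsto(\arctan f(x))_{f\in H}$. Its range $L_H$ is compact and metrizable.

We construct countable sets $A_1\subseteq A_2\subseteq\cdots$ in $A(X)$, starting with $A_1=T^{-1}(D)$. Given $A_k$, use (D1) and (D3) to write $\pi_{A_k}=p_k\circ q_k$, where $q_k$ maps $\beta X$ onto a compact metrizable space $Z_k$ with $\dim Z_k\leq n$. Choose countably many continuous functions $d$ on $Z_k$ that separate its points, and let $H_k\subseteq C_*(X)$ consist of the functions $(d\circ q_k)|_X$. Take $A_{k+1}$ to be the union of $H_k$, the function ring generated by $A_k$, and the preimage under $T$ of the function ring generated by $T(A_k)$.

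Set $A=\bigcup_kA_k$. Both $A$ and $T(A)$ are countable function rings, and $D\subseteq T(A)$. Since $H_k\subseteq A_{k+1}$, the map $q_k$ is constant on the fibers of $\pi_{A_{k+1}}$. Hence $q_k=r_k\circ\pi_{A_{k+1}}$ for a continuous map $r_k$, and the composition
\[ L_{A_{k+1}}\stackrel{r_k}{\longrightarrow}Z_k\stackrel{p_k}{\longrightarrow}L_{A_k}\]
is the coordinate projection. Now $L_A$ is the inverse limit of the spaces $L_{A_k}$, so it is also an inverse limit of the spaces $Z_k$. By (D4), $\dim L_A\leq n$. Applying $\arctan$ in each coordinate embeds $X_A$ in $L_A$. Thus $\dim X_A\leq n$ by (D2).
\end{proof}

\begin{thm}\label{t-dim}
Let $X$ and $Y$ be Tychonoff spaces. If $A(X)$ and $A(Y)$ are homeomorphic, then $\dim X=\dim Y$. In particular, $t$-equivalent spaces have the same dimension.
\end{thm}

\begin{proof}
Let $T:A(X)\to A(Y)$ be a homeomorphism. By symmetry, it suffices to assume that $\dim X\leq n<\infty$ and to prove that $\dim Y\leq n$.

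Consider a finite cover of $Y$ by sets $\{g_j\neq0\}$, where $g_j\in C_*(Y)$. Apply Lemma \ref{l-red} with $D=\{g_j\}$, and put $B=T(A)$. By Lemma \ref{l-ring}, $A$ and $B$ are countable compatible subgroups of $C(X_A)$ and $C(Y_B)$, and $T$ restricts to a homeomorphism between them. Corollary \ref{c-dec} gives
\[ \dim Y_B=\dim X_A\leq n.\]
Regarded as functions on $Y_B$, the $g_j$ define a finite cozero cover of $Y_B$. It is refined by a finite cozero cover in which each point lies in at most $n+1$ members. Taking preimages under $e_B$ gives the required refinement in $Y$.
\end{proof}

\begin{cor}
The spaces $C_p(\{0,1\}^\N)$ and $C_p([0,1]^n)$, $n\in\N$, are pairwise nonhomeomorphic.
\end{cor}

\section{Covering properties}\label{s4}

In this section, $T:A(X)\to C(Y)$ is a homeomorphism onto its range. After a translation, we may assume that $T0=0$. Continuity of $T^{-1}$ at $0$ shows that for each $x\in X$, there are a finite set $H_x\subseteq Y$ and a rational number $\ep_x>0$ so that
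\begin{equation}\label{e-emb} f\in A(X),\ \|Tf\|_{H_x}\leq\ep_x\implies|f(x)|<1.\end{equation}

The {\em Lindel\"of number} $l(X)$ is the least infinite cardinal $\kappa$ such that every open cover of $X$ has a subcover of cardinality at most $\kappa$. The next proof plays witness sets against control sets directly, without Theorem \ref{t-sel}.

\begin{thm}\label{t-lin}
If $A(X)$ is homeomorphic to a subspace of $C_p(Y)$, then $l(X)\leq l(Y)$. In particular, $t$-equivalent spaces have the same Lindel\"of number.
\end{thm}

\begin{proof}
Put $\kappa=l(Y)$ and let $\cV$ be an open cover of $X$. Denote by $J$ the set of continuous functions $\chi:X\to[0,1]$ for which $\{\chi\neq0\}$ is covered by finitely many members of $\cV$. Every finite subset of $X$ is contained in $\{\chi=1\}$ for some $\chi\in J$.

Let $h\in A(X)$ and let $\ep>0$ be rational. The set $N=\{y\in Y:|Th(y)|>\ep\}$ is an $F_\sigma$ in $Y$, so $l(N)\leq\kappa$. If $y\in N$ and $\chi\in J$ equals $1$ on an $(h,\ep)$-witness set for $y$, then $|T(\chi h)(y)|>\ep$. Hence there is a set $J(h,\ep)\subseteq J$ of cardinality at most $\kappa$ so that
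\begin{equation}\label{e-cov} \{|Th|>\ep\}\subseteq\bigcup_{\chi\in J(h,\ep)}\{|T(\chi h)|>\ep\}.\end{equation}
By closing off in $\omega$ steps, we obtain a function ring $A\subseteq A(X)$ of cardinality at most $\kappa$ that contains $J(h,\ep)$ for all $h\in A$ and all rational $\ep>0$. It suffices to show that the sets $\{\chi\neq0\}$, $\chi\in J\cap A$, cover $X$.

Fix $x\in X$ and write $\ep=\ep_x$. For each $y\in H_x$, choose a $(\delta_y,\ep)$-control set $F_y\subseteq X$ for $y$, and let $F$ be the union of these sets. By Lemma \ref{l-ring} and (C3), there exists $h\in A$ so that $h(x)=1$ and
\begin{equation}\label{e-van} h(x')=0\quad\text{whenever } x'\in F\text{ and }e_A(x')\neq e_A(x).\end{equation}
By (\ref{e-emb}), $|Th(y)|>\ep$ for some $y\in H_x$. By (\ref{e-cov}), $|T(\chi h)(y)|>\ep$ for some $\chi\in J\cap A$. Since $F_y$ is a control set, there exists $x'\in F_y$ with $\chi(x')h(x')\neq0$. Now (\ref{e-van}) gives $e_A(x')=e_A(x)$. As $\chi\in A$, we conclude that $\chi(x)=\chi(x')\neq0$.
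\end{proof}

\begin{prop}\label{p-im}
For every countable function ring $A\subseteq A(X)$, the space $X_A$ is a countable union of continuous images of closed subsets of $Y$.
\end{prop}

\begin{proof}
Regard $A$ as a subgroup of $C(X_A)$, and apply Theorem \ref{t-sel} to $T|_A$ for every rational $\ep>0$. In total, this produces countably many continuous maps from closed subsets of $Y$ into $X_A$.

Let $x\in X$. For each $y\in H_x$, the values at $y$ of finitely many of these maps form a $(\delta_y,\ep_x)$-control set for $y$. Let $F\subseteq X_A$ be the union of these sets. If $e_A(x)\notin F$, then (C3) gives $f\in A$ with $f(x)=1$ and $f=0$ on $F$. But then $\|Tf\|_{H_x}\leq\ep_x$, contrary to (\ref{e-emb}). So $e_A(x)$ is in the range of one of the maps.
\end{proof}

A space has the {\em Menger property} if, for any sequence $(\cV_n)$ of open covers, there are finite families $\cW_n\subseteq\cV_n$ whose union is a cover. It has the {\em Rothberger property} if each $\cW_n$ can be taken to have one member. It has the {\em Hurewicz property} if the finite families can be chosen so that each point is covered by $\cW_n$ for all large $n$. Each of these properties implies the Lindel\"of property, and passes to closed subspaces, continuous images and countable unions.

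\begin{thm}\label{t-men}
Suppose that $A(X)$ is homeomorphic to a subspace of $C_p(Y)$. If $Y$ has the Menger, Rothberger or Hurewicz property, then so does $X$.
\end{thm}

\begin{proof}
Let $(\cV_n)$ be a sequence of open covers of $X$. By Theorem \ref{t-lin}, $X$ is Lindel\"of. Passing to refinements, we may assume that each $\cV_n$ consists of countably many sets $\{f\neq0\}$ with $f\in C_*(X)$. Let $A$ be the function ring generated by all these functions. Then each $\cV_n$ is the preimage under $e_A$ of an open cover of $X_A$. By Proposition \ref{p-im}, $X_A$ has the property in question. Make the selection in $X_A$ and take preimages.
\end{proof}

\section{Finite powers}\label{s5}

Cook \cite{Co} constructed a nondegenerate metrizable continuum $M$ such that every continuous map from a subcontinuum of $M$ into $M$ is either constant or the inclusion. In this section, let
\[ X=M\times\{1,\dots,m\}\quad\text{and}\quad Y=M\times\{1,\dots,n\},\]
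where $m,n\in\N$. Thus $C_p(X)=C_p(M)^m$ and $C_p(Y)=C_p(M)^n$. For $c\in M$, denote by $X_c$ and $Y_c$ the finite sets of points of $X$ and $Y$ with first coordinate $c$.

\begin{lem}\label{l-cook}
Let $T:C(X)\to C(Y)$ be continuous, with $T0=0$. Let $\ep>0$ and let $C$ be a nondegenerate subcontinuum of $M$. There are a nondegenerate continuum $C'\subseteq C$, a finite set $D\subseteq X$ and $\delta>0$ so that, for all $c\in C'$ and $f\in C(X)$,
\[ \|f\|_{X_c\cup D}<\delta\implies\|Tf\|_{Y_c}\leq\ep.\]
\end{lem}

\begin{proof}
Apply Theorem \ref{t-sel}. By the Baire Category Theorem, for some $k$ the closed set $\{c\in C:(c,1)\in P_k\}$ has nonempty interior in $C$. It therefore contains a nondegenerate continuum $C_1$. Each map $c\mapsto\xi_{k,i}(c,1)$ takes $C_1$ into a single copy of $M$. So it is either constant or of the form $c\mapsto(c,l)$. Let $D_1$ be the set of values of the constant ones. Then $X_c\cup D_1$ is a $(\delta_k,\ep)$-control set for $(c,1)$ whenever $c\in C_1$.

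Repeat the argument inside $C_1$ for the second copy of $M$ in $Y$, and so on. Take $C'$ to be the last continuum obtained, $D$ the union of the finite sets, and $\delta$ the least of the numbers $\delta_k$ used.
\end{proof}

The way this lemma is exploited below is modeled on the connectedness argument of Krupski and Marciszewski \cite{KM1}.

\begin{thm}\label{t-cook}
If $m\neq n$, then $C_p(M)^m$ and $C_p(M)^n$ are not homeomorphic. In particular, $C_p(M)$ is not homeomorphic to its square.
\end{thm}

\begin{proof}
Suppose that $m<n$ and that $T:C(X)\to C(Y)$ is a homeomorphism with $T0=0$. Apply Lemma \ref{l-cook} first to $T^{-1}$ and then to $T$. We obtain a nondegenerate continuum $C\subseteq M$, finite sets $D_1\subseteq Y$, $D_2\subseteq X$ and numbers $\al,\beta>0$ so that, for all $c\in C$,
\begin{align}
\|g\|_{Y_c\cup D_1}<\al&\implies\|T^{-1}g\|_{X_c}\leq1,\label{e1}\\
\|f\|_{X_c\cup D_2}<\beta&\implies\|Tf\|_{Y_c}\leq\al/2.\label{e2}
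\end{align}
By continuity of $T^{-1}$ and $T$ at $0$, choose successively a finite set $D_3$ with $D_1\subseteq D_3\subseteq Y$, a number $\gamma\in(0,\al)$, and a finite set $D_4\subseteq X$ so that
\begin{align}
\|g\|_{D_3}<\gamma&\implies\|T^{-1}g\|_{D_2}<\beta,\label{e3}\\
f=0\text{ on }D_4&\implies\|Tf\|_{D_3}<\gamma.\label{e4}
\end{align}

Since $C$ is infinite, we may fix $c\in C$ with $X_c\cap D_4=\emptyset$ and $Y_c\cap D_3=\emptyset$. Identify functions on $X_c$ and $Y_c$ with vectors in $\R^m$ and $\R^n$, under the maximum norms. Choose linear maps $a\mapsto f_a$ from $\R^m$ to $C(X)$ and $b\mapsto g_b$ from $\R^n$ to $C(Y)$ so that
\[ f_a|_{X_c}=a,\quad f_a|_{D_4}=0,\quad g_b|_{Y_c}=b,\quad g_b|_{D_3}=0.\]

Let $Q=[-2,2]^m$ and define $\phi:Q\to\R^n$ by $\phi(a)=(Tf_a)|_{Y_c}$. By (\ref{e4}) and (\ref{e1}), $\phi$ maps $\partial Q$ into $\Omega=\{b\in\R^n:\|b\|\geq\al\}$. The space $\Omega$ has the homotopy type of an $(n-1)$-sphere, and $m<n$. Hence $\phi|_{\partial Q}$ extends to a continuous map $\psi:Q\to\Omega$. Put
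\[ v_a=Tf_a+g_{\psi(a)-\phi(a)},\qquad a\in Q.\]
Then $v_a$ depends continuously on $a$, $v_a|_{Y_c}=\psi(a)$, and $\|v_a\|_{D_3}<\gamma$ by (\ref{e4}).

For $a\in\partial Q$, we have $v_a=Tf_a$. So the continuous map $a\mapsto(T^{-1}v_a)|_{X_c}$ from $Q$ to $\R^m$ is the identity on $\partial Q$. By Brouwer's theorem, it vanishes at some $a\in Q$. For this $a$, (\ref{e3}) shows that $\|T^{-1}v_a\|_{X_c\cup D_2}<\beta$. Now (\ref{e2}) gives $\|\psi(a)\|\leq\al/2$, contrary to $\psi(a)\in\Omega$.
\end{proof}

\section{Comparison with weak topologies}\label{s6}

In this last section, $E$ is a real Banach space and $E_w$ denotes $E$ with its weak topology. Give $E^*$ the norm topology. A continuous map $T$ from a function space into $E_w$ can be regarded as a continuous map into $C(E^*)$, by setting $Tf(\mu)=\mu(Tf)$. Control sets and witness sets are understood in this sense.

\begin{lem}\label{l-bdd}
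Let $A$ be a separable compatible subgroup of $C(X)$ and let $T:A\to E_w$ be continuous, with $T0=0$. Then $T$ is norm bounded on some neighborhood of $0$.
\end{lem}

\begin{proof}
Apply Theorem \ref{t-sel} with $Y=E^*$ and $\ep=1$. By the Baire Category Theorem, some $P_k$ contains a closed ball $B$ of radius $r>0$. We show that each $\xi_{k,i}$ is constant on $B$.

Let $h=h_{k,i}$ and let $L$ be the segment joining two points $\mu_0,\mu_1\in B$. By Theorem \ref{t-sel}(2) and compactness, there exists $\gamma>0$ so that $|\mu(Th)|\geq1+\gamma$ for all $\mu\in L$. By continuity of $T$ at $h$, there is a finite set $G\subseteq X$ so that
\[ f=h\text{ on }G\implies|\mu_0(Tf-Th)|<\gamma\text{ and }|\mu_1(Tf-Th)|<\gamma.\]
By convexity, $G$ is an $(h,1)$-witness set for every $\mu\in L$. Theorem \ref{t-sel}(2) gives $\xi_{k,i}(L)\subseteq G$. Since $L$ is connected and $G$ is finite, $\xi_{k,i}(\mu_0)=\xi_{k,i}(\mu_1)$.

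Thus a single finite set $F$ is a $(\delta_k,1)$-control set for all $\mu\in B$. If $\|f\|_F<\delta_k$, then $|\mu(Tf)|\leq1$ for all $\mu\in B$, and hence $\|Tf\|\leq1/r$.
\end{proof}

\begin{thm}\label{t-bdd}
For any Tychonoff space $X$, every continuous map $T:A(X)\to E_w$ is norm bounded on a neighborhood of each point.
\end{thm}

\begin{proof}
By translation, it suffices to consider the point $0$ and to assume that $T0=0$. Suppose that $T$ is unbounded on every neighborhood of $0$. Identify $C_*(X)$ with $C(\beta X)$. Fix $n\in\N$ and consider the open sets
\[ O_f=\{p\in(\beta X)^n:|f(p_i)|<1/n\text{ for all $i$}\},\]
where $f\in C_*(X)$ and $\|Tf\|>n$.

These sets cover $(\beta X)^n$. Indeed, given $p$, let $F=X\cap\{p_1,\dots,p_n\}$. By assumption, there exists $h\in A(X)$ with $\|h\|_F<1/n$ and $\|Th\|>n$. Choose a norm one functional $\mu$ with $|\mu(Th)|>n$, and an $(h,n)$-witness set $G$ for $\mu$ that contains $F$. There exists $f\in C(\beta X)$ that agrees with $h$ on $G$ and vanishes at each $p_i\notin X$. Then $\|Tf\|>n$ and $p\in O_f$.

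Choose a finite subcover for each $n$, and let $A\subseteq C_*(X)$ be the countable function ring generated by all the functions used. Apply Lemma \ref{l-bdd} to $T|_A$, with $A$ regarded as a subgroup of $C(X_A)$. For sufficiently large $n$, we obtain a point $p\in X^n$ so that $\|Tf\|\leq n$ whenever $f\in A$ and $|f(p_i)|<1/n$ for all $i$. This point is not covered by the $n$-th subcover, a contradiction.
\end{proof}

\begin{cor}
Let $X$ be a Tychonoff space and let $E$ be an infinite dimensional Banach space. No continuous map from $C_p(X)$ to $E_w$ is open. In particular, $C_p(X)$ and $E_w$ are not homeomorphic.
\end{cor}

\begin{proof}
Every nonempty open subset of $E_w$ is unbounded. Apply Theorem \ref{t-bdd}.
\end{proof}

\end{document}
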